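\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mdframed,xcolor}
\usepackage[margin=1in]{geometry}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\dist}{\texttt{dist}}
\newcommand{\mst}{\texttt{mst}}
\newcommand{\GC}{\texttt{GC}}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cP}{\mathcal{P}}

\title{Tight Bounds for Light 3-Spanners,\\ and New Bounds for Larger Stretch}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Le and Solomon proved that lightness $O(\eps^{-1}n^{1/k})$ suffices for stretch $(1+\eps)(2k-1)$ in $n$-node graphs. Bodwin and Flics gave a conditional lower bound of $\Omega(\eps^{-1/k}n^{1/k})$ at the single scale $\eps=\Theta(n^{-1/(2k-1)})$.

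We settle the case $k=2$. For all $0\le\eps\le 1/4$, the optimal lightness is
$$\Theta\left(\min\{\eps^{-1}n^{1/2},\ n^{3/4}\}\right).$$
So the factor $\eps^{-1}$ is necessary, and the optimal lightness of $3$-spanners is $\Theta(n^{3/4})$; the previous bounds were $\Omega(n^{2/3})$ and $O(n)$. For $k=3$ we extend the Bodwin--Flics bound to all larger $\eps\le1/6$, and raise it to $\Omega(\eps^{-2/3}n^{1/3})$ when $\eps\ge(\log n)^{-1/4}$. For every constant $k\ge2$ we improve their bound by a power of $\log n$ under the same hypothesis, and we prove an upper bound of $O(n^{1/k+1/k^2})$ at stretch exactly $2k-1$. A gap remains for $k\ge3$.

Our method also disproves the weighted girth conjecture of Elkin, Neiman, and Solomon, by a constant factor, at girths $3$ and $5$.
\end{abstract}

\section{Introduction}

This paper asks how much edge weight is needed to approximate the distances of a graph. Input graphs are connected and have positive weights.

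\begin{definition}[Spanners and Lightness]
A spanning subgraph $H$ of $G$ is a \emph{$t$-spanner} if $\dist_H(u,v)\le t\cdot\dist_G(u,v)$ for every pair of nodes. Its \emph{lightness} is $w(H)/w(\mst(G))$. The lightness of a graph on its own is its lightness as a spanner of itself.
\end{definition}

If size is measured in edges, then $O(n^{1+1/k})$ edges suffice for stretch $2k-1$ \cite{ADDJS93}. The reason is the \emph{Moore bound}, which limits an $n$-node graph of girth $>2k$ to $O(n^{1+1/k})$ edges. Erd\H{o}s conjectured that this limit is attained.

\begin{conjecture}[Girth Conjecture $\GC(k)$ \cite{Erdos}]
For infinitely many $n$, some $n$-node graph has girth $>2k$ and $\Omega(n^{1+1/k})$ edges.
\end{conjecture}

The conjecture holds for $k\in\{1,2,3,5\}$ (see \cite{Wenger91}).

Let $L_k(n,\eps)$ be the least $L$ such that every $n$-node graph has a $(1+\eps)(2k-1)$-spanner of lightness at most $L$. This quantity is nonincreasing in $\eps$. Throughout, $k$ is a constant, $n$ is sufficiently large, hidden constants depend only on $k$, and $0^{-1}=\infty$. Following earlier work \cite{CDNS92,ENS15,CW18}, the best known bounds are these (see Table~\ref{tbl}).

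\begin{theorem}[\cite{LS23,Bodwin25}]\label{thm:LS}
For $0<\eps<1$, we have $L_k(n,\eps)=O(\eps^{-1}n^{1/k})$.
\end{theorem}

\begin{theorem}[\cite{BF24}]\label{thm:BF}
Let $k\ge2$ and assume $\GC(k-1)$. For infinitely many $n$ and some $\eps=\Theta(n^{-1/(2k-1)})$, we have $L_k(n,\eps)=\Omega(\eps^{-1/k}n^{1/k})=\Omega(n^{2/(2k-1)})$.
\end{theorem}

\begin{table}[t]
\centering\renewcommand{\arraystretch}{1.3}
\begin{tabular}{llll}
$k$ & Range of $\eps$ & Lightness & Citation\\\hline
all & $\eps=0$ & $O(n)$ & \cite{ADDJS93}\\
all & $0<\eps<1$ & $O(\eps^{-1}n^{1/k})$ & \cite{LS23,Bodwin25}\\
$\ge2$ & $\eps\ge0$ & $O(n^{1/k+1/k^2})$ & this paper\\\hline\hline
$\ge2$ & $\Theta(n^{-1/(2k-1)})$ & $\Omega(n^{2/(2k-1)})$ & \cite{BF24}, given $\GC(k-1)$\\
$\ge2$ & $O(n^{-1/(2k-1)})$ & $\Omega(n^{2/(2k-1)}\log^{1/(k(2k-1))}n)$ & this paper, given $\GC(k-1)$\\
$2$ & $[0,1/4]$ & $\Theta(\min\{\eps^{-1}n^{1/2},n^{3/4}\})$ & this paper\\
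$3$ & $[n^{-1/5},1/6]$ & $\Omega(\eps^{-1/3}n^{1/3})$ & this paper\\
$3$ & $[\log^{-1/4}n,1/6]$ & $\Omega(\eps^{-2/3}n^{1/3})$ & this paper
\end{tabular}
\caption{\label{tbl}Bounds on the lightness of $(1+\eps)(2k-1)$-spanners for constant $k$.}
\end{table}

These theorems leave open whether the factor $\eps^{-1}$ is necessary for any $k\ge2$. They also do not determine the optimal lightness at any exact stretch $2k-1\ge3$. We answer both questions at $k=2$, with no hypothesis.

\begin{theorem}[Main Result]\label{thm:main}
For all $0\le\eps\le1/4$,
$$L_2(n,\eps)=\Theta\left(\min\{\eps^{-1}n^{1/2},\ n^{3/4}\}\right).$$
In particular, the worst-case lightness of $3$-spanners is $\Theta(n^{3/4})$.
\end{theorem}

The upper bound of $n^{3/4}$ is a case of the next theorem. At exact stretch, Theorem~\ref{thm:LS} gives only $O(n^{1/(k-1)})$, by using it with $k-1$ in place of $k$.

\begin{theorem}[Upper Bound]\label{thm:upper}
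For $k\ge2$, we have $L_k(n,0)=O(n^{1/k+1/k^2})$.
\end{theorem}

For $k=3$ we obtain unconditional lower bounds over a range of $\eps$ that includes all small constants.

\begin{theorem}[Stretch 5]\label{thm:five}
\ 
\begin{enumerate}
\item[(a)] For $n^{-1/5}\le\eps\le1/6$, we have $L_3(n,\eps)=\Omega(\eps^{-1/3}n^{1/3})$.
\item[(b)] For $(\log n)^{-1/4}\le\eps\le1/6$, we have $L_3(n,\eps)=\Omega(\eps^{-2/3}n^{1/3})$.
\end{enumerate}
\end{theorem}

Finally, Theorem~\ref{thm:BF} can be strictly improved for every $k$ without changing its hypothesis.

\begin{theorem}[General Stretch]\label{thm:general}
Let $k\ge2$ and assume $\GC(k-1)$. For infinitely many $n$ and $\eps=O(n^{-1/(2k-1)})$,
$$L_k(n,\eps)=\Omega\left(n^{\frac{2}{2k-1}}(\log n)^{\frac1{k(2k-1)}}\right).$$
\end{theorem}

\subsection{Consequences for the Weighted Girth Conjecture}

\begin{definition}[Weighted Girth \cite{ENS15}]
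The \emph{weighted girth} of a graph is the minimum of $w(C)/\max_{e\in C}w(e)$ over its cycles $C$.
\end{definition}

\begin{conjecture}[Weighted Girth Conjecture \cite{ENS15}]
For each integer $g\ge3$, the largest lightness of an $n$-node graph of weighted girth $g$ is achieved by a graph with unit weights.
\end{conjecture}

Bodwin and Flics refuted variants in which $g$ is not an integer or the weighted girth must exceed $g$. They singled out the conjecture itself as the main open problem on light spanners. It is false as well.

\begin{theorem}\label{thm:wgc}
There are $n$-node graphs of weighted girth exactly $3$ and lightness $(1-o(1))n$. There are also $n$-node graphs of weighted girth exactly $5$ and lightness $(1/\sqrt2-o(1))\sqrt n$.
\end{theorem}

For comparison, a unit-weight graph has lightness at most $n/2$. If it has girth $5$, then it has no $4$-cycle and hence at most $(1/2+o(1))n^{3/2}$ edges \cite{KST54}, so its lightness is at most $(1/2+o(1))\sqrt n$. The separations are by factors $2$ and $\sqrt2$. They say nothing against a version of the conjecture that allows a constant-factor loss.

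\subsection{Remaining Gaps and Technical Overview}

The natural extension of Theorem~\ref{thm:main} would be
\begin{equation}\label{eq:goal}
L_k(n,\eps)=\Theta\left(\min\{\eps^{-1},n^{1/k^2}\}\cdot n^{1/k}\right)\qquad\text{for }0\le\eps\le\tfrac1{2k}.
\end{equation}
Theorems~\ref{thm:LS} and~\ref{thm:upper} give the upper bound in \eqref{eq:goal} for all $k\ge 2$. We prove the lower bound only for $k=2$. At stretch exactly $5$, our bounds are $\Omega(n^{2/5}\log^{1/15}n)$ and $O(n^{4/9})$. For $k\ge4$, our gain over the lower bound of \cite{BF24} is only logarithmic.

There is a reason to expect larger $k$ to be hard: by the argument of \cite[Section 3]{BF24}, the lower bound in \eqref{eq:goal} at constant $\eps$ implies $\GC(k)$. This is no obstacle for $k=2,3$, where $\GC(k)$ is known.

All our lower bounds come from one object: a graph of girth $>2k$ whose nodes are grouped into clusters, so that contracting the clusters leaves girth $\ge2k$. Bodwin and Flics implicitly build such an object by starting from the contracted graph and splitting its nodes at random. For $k=2$ we go in the other direction. We start from an extremal graph of girth $>4$ and merge its nodes at random, which loses only a constant fraction of the edges. For $k=3$ random merging creates too many $4$-cycles, so we overlay copies of a girth-$8$ graph algebraically. For general $k$ we keep the splitting approach of \cite{BF24}, but choose the splitting with a theorem of Delcourt and Postle \cite{DP22}.

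Such splittings have been studied for their own sake. Axenovich and Martin \cite{AM22} showed that $K_m$ is a contraction of a $C_4$-free graph with clusters of size $O(m^{1/3})$; see also \cite{BTT23}. This is essentially the extreme case of our Lemma~\ref{lem:two}, and their construction could replace ours when $\eps=0$. We have not seen it connected to lightness before.

\section{Lower Bounds for Light Spanners}

\subsection{From Nested Pairs to Lightness}

\begin{definition}[Nested Pairs]
Let $F$ be an unweighted graph and $\cP$ a partition of its nodes into \emph{clusters}. The \emph{quotient} $F/\cP$ is the multigraph obtained by contracting every cluster and keeping every edge. Loops and parallel pairs count as cycles of lengths $1$ and $2$. The pair $(F,\cP)$ is \emph{$k$-nested} if $F$ has girth $>2k$ and $F/\cP$ has girth $\ge2k$.
\end{definition}

\begin{lemma}\label{lem:reduce}
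Let $s\ge1$, and let $(F,\cP)$ be $k$-nested with at most $m$ clusters and at most $ms$ nodes. For all $n\ge|V(F)|$ and $0\le\eps\le1/(2ks)$,
$$L_k(n,\eps)\ge\frac{|E(F)|}{2m}.$$
\end{lemma}

\begin{mdframed}[backgroundcolor=gray!20]
\textbf{Construction of the weighted graph $G$.}
\begin{itemize}
\item Give every edge of $F$ weight $s$.
\item Inside each cluster, add a spanning star whose edges have weight $1$.
\item If the graph is disconnected, connect it with bridges of weight $s$.
\item Reach $n$ nodes by adding pendant edges of total weight at most $s$.
\end{itemize}
\end{mdframed}

\begin{proof}
The stars, the pendant edges, and at most $m-1$ edges of weight $s$ form a spanning tree. So $w(\mst(G))\le ms+s+(m-1)s=2ms$.

Let $C$ be a cycle of $G$ through an edge $e$ of $F$. The $F$-edges of $C$ form a nonempty closed trail in $F/\cP$, so there are at least $2k$ of them. If there are exactly $2k$, then $C$ also uses a star edge, since $F$ has girth $>2k$. In either case $w(C)\ge2ks+1$.

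Hence the endpoints of $e$ are at distance at least $(2k-1)s+1>(1+\eps)(2k-1)s$ in $G-e$. Every spanner of the given stretch therefore contains $E(F)$, and has weight at least $s|E(F)|$.
\end{proof}

\subsection{Construction for Stretch 3}

For a finite field $K$, let $\Pi(K)$ be the bipartite graph on points $(x,y)\in K^2$ and lines $(a,b)\in K^2$, with an edge when $y=ax+b$. It is $|K|$-regular. It has girth at least $6$, because two points lie on at most one line.

\begin{lemma}\label{lem:two}
For every prime $q$ and every $s\ge1$, there is a $2$-nested pair with $2q^2$ nodes, at most $2\lceil q^2/s\rceil$ clusters, and at least $(1-3s^2/q)q^3$ edges.
\end{lemma}

\begin{proof}
Let $r=\lceil q^2/s\rceil$. Color the points of $\Pi(\F_q)$ independently and uniformly with $r$ colors. Color the lines in the same way with $r$ other colors. The clusters are the nonempty color classes. Delete every edge whose pair of endpoint colors also occurs on another edge. The remaining graph has girth at least $6$. Its quotient is simple and bipartite, so it has girth at least $4$.

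Fix an edge $e$. Fewer than $2q$ other edges share an endpoint with $e$, and each has the same color pair with probability $1/r$. Each of the fewer than $q^3$ remaining edges has the same color pair with probability $1/r^2$. So $e$ is deleted with probability at most
$$\frac{2q}{r}+\frac{q^3}{r^2}\le\frac{2s}{q}+\frac{s^2}{q}\le\frac{3s^2}{q}.$$
Some coloring deletes at most the expected number of edges.
\end{proof}

\subsection{Constructions for Stretch 5}

The first construction partitions a dense part of an affine plane into pieces of girth at least $8$.

\begin{lemma}\label{lem:fiveA}
For every prime $q$ and integer $1\le s\le q$, there is a $3$-nested pair with $2s^2q^3$ nodes, $2sq^3$ clusters, and $s^2q^4$ edges.
\end{lemma}

\begin{proof}
Write $K=\F_{q^2}=\F_q+\omega\F_q$, and fix $I\subseteq\F_q$ of size $s$. For $i,j\in I$, put
$$X_i=\{t+i\omega:t\in\F_q\},\qquad A_j=\{t+(t^2+j)\omega:t\in\F_q\}.$$
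Let $F_{ij}$ be the subgraph of $\Pi(K)$ induced by the points in $X_i\times K$ and the lines in $A_j\times K$. It has $2q^3$ nodes and $q^4$ edges. Let $F$ be the disjoint union of the $F_{ij}$. A cluster consists of the $s$ copies of one point or one line. The $X_i$ are pairwise disjoint, and so are the $A_j$. Thus the quotient is a subgraph of $\Pi(K)$ and has girth at least $6$.

It remains to exclude a $6$-cycle in $F_{ij}$. Such a cycle is a triangle whose corners have distinct first coordinates $x_1,x_2,x_3\in X_i$ and whose sides have distinct slopes $a_1,a_2,a_3\in A_j$. Adding up the changes in $y$ along the sides gives
$$a_1(x_2-x_1)+a_2(x_3-x_2)+a_3(x_1-x_3)=0.$$
Therefore $(a_1-a_3)/(a_2-a_3)=-(x_3-x_2)/(x_2-x_1)\in\F_q$. So $a_1,a_2,a_3$ are collinear in $K\cong\F_q^2$. This is impossible, because $A_j$ is a parabola.
\end{proof}

The second construction places $s$ graphs of girth at least $8$ on one common node set. Each is a form of Wenger's graph \cite{Wenger91}.

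\begin{mdframed}[backgroundcolor=gray!20]
\textbf{Overlay Construction.}
\begin{itemize}
\item Let $q\equiv3\pmod4$ be prime and let $A$ be the set of nonzero squares in $\F_q$. Note that $-1\notin A$.
\item Given parameters $t_i,w_i\in\F_q$ for $i\in[s]$, put $f_i(x)=(x+t_i,\ (x+t_i)^2+w_i)$.
\item The graph $F_i$ has left nodes $(x,y)\in\F_q\times\F_q^2$ and right nodes $(a,b)\in A\times\F_q^2$. They are adjacent when $y-b=af_i(x)$.
\item Let $F$ be the disjoint union of $F_1,\dots,F_s$. A cluster consists of the $s$ copies of one node.
\end{itemize}
\end{mdframed}

\begin{lemma}\label{lem:fiveB}
If $q$ is sufficiently large and $s^4\le\frac14\log_2q$, then some choice of parameters makes this pair $3$-nested. It has at most $2sq^3$ nodes, at most $2q^3$ clusters, and $sq^3(q-1)/2$ edges.
\end{lemma}

The counts are immediate. We prove the rest in the next subsection.

\subsection{Cycle Analysis of the Overlay}

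First, $F_i$ has girth at least $8$ for any parameters. Suppose it has a cycle $(x_1,y_1),(a_1,b_1),\dots,(x_r,y_r),(a_r,b_r)$ with $r\in\{2,3\}$. Put $c_h=a_h-a_{h-1}$, with cyclic indices. Two neighbors of a node with equal first coordinates must coincide. So the $c_h$ are nonzero and the $x_h$ are distinct. Summing $b_{h-1}-b_h=c_hf_i(x_h)$ gives $\sum c_hf_i(x_h)=0$, and also $\sum c_h=0$. But two or three distinct points of a parabola are affinely independent.

To study the quotient, associate with each $(i,j,i',j')\in[s]^4$ the following polynomials in the parameters:
\begin{gather*}
u=t_i-t_j,\quad u'=t_{i'}-t_{j'},\quad v=w_i-w_j,\quad v'=w_{i'}-w_{j'},\\
c=t_i+t_j-t_{i'}-t_{j'},\qquad\mu=c(u'-u).
\end{gather*}
Two types of tuples receive a \emph{test polynomial} $P$:
\begin{itemize}
\item Type I: $i=j$ and $i'\ne j'$. Here $P=v'(v'-\mu)$.
\item Type II: $i\ne j$, $i'\ne j'$, and $\{i,j\}\ne\{i',j'\}$. Here $P=(v-v')^2-2\mu(v+v')+\mu^2$.
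\end{itemize}
In both types the linear forms $c$ and $u'-u$ are nonzero. So $\mu$ is a nonzero polynomial in the $t$-variables. Below, a \emph{nonsquare} is an element of $\F_q\setminus(A\cup\{0\})$.

\begin{lemma}\label{lem:test}
If every test polynomial evaluates to a nonsquare, then the quotient has girth at least $6$.
\end{lemma}

\begin{proof}
For $i\ne j$, the tuple $(i,i,i,j)$ has $P=(w_i-w_j)(w_i-w_j-(t_i-t_j)^2)$. Since this is a nonsquare, $w_i\ne w_j$ and $t_i\ne t_j$. Hence $f_i(x)\ne f_j(x)$, and the quotient is a simple bipartite graph.

Suppose it has a $4$-cycle on $(x,y)\ne(x',y')$ and $(a,b)\ne(a',b')$, with
$$y-b=af_i(x),\quad y'-b=af_j(x'),\quad y-b'=a'f_{i'}(x),\quad y'-b'=a'f_{j'}(x').$$
Then $y-y'=a(f_i(x)-f_j(x'))=a'(f_{i'}(x)-f_{j'}(x'))$. Put $\delta=x-x'$ and $\rho=a'/a\in A$. Divide by $a$, and subtract $x+x'+t_{i'}+t_{j'}$ times the first coordinate from the second. This gives
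\begin{equation}\label{eq:cycle}
(\delta+u,\ c(\delta+u)+v)=\rho\,(\delta+u',\ v'),
\end{equation}
where both sides vanish exactly when $y=y'$. There are five cases.
\begin{enumerate}
\item $(i,j)=(i',j')$. If $\rho=1$, then $(a,b)=(a',b')$. Otherwise \eqref{eq:cycle} forces $\delta+u=v=0$. Then $i=j$, so $\delta=0$ and $y=y'$. Both outcomes are excluded.
\item $i=j\ne i'=j'$. Here $u=u'=v=v'=0$ and $c\ne0$. So $\delta=0$ and $y=y'$, which is excluded.
\item $i\ne j$ and $(i',j')=(j,i)$. Here $c=0$ and $v'=-v\ne0$. So $\rho=-1$, which is not in $A$.
\item Exactly one of $i=j$ and $i'=j'$ holds. By swapping the right nodes, we may assume the tuple has Type I. Then \eqref{eq:cycle} reads $\delta=\rho(\delta+u')$ and $c\delta=\rho v'$. Multiplying the first equation by $c$ and substituting the second gives $v'-\mu=\rho v'$. So $P=\rho v'^2$ is a square, a contradiction.
\item The tuple has Type II. Put $z=\delta+u$. The two vectors in \eqref{eq:cycle} have zero determinant, so $cz^2+(\mu+v-v')z+v(u'-u)=0$. Hence
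$$(2cz+\mu+v-v')^2=(\mu+v-v')^2-4\mu v=P,$$
a contradiction.\qedhere
\end{enumerate}
\end{proof}

Let $\chi$ be the quadratic character of $\F_q$, with $\chi(0)=0$. We use Weil's bound \cite[Theorem 5.41]{LN97}: if $g\in\F_q[z]$ is not a constant times a square, then $|\sum_z\chi(g(z))|\le\deg(g)\sqrt q$. Making many polynomials nonsquares at once is a standard use of this bound, once they are shown to be independent.

\begin{lemma}\label{lem:weil}
If $q$ is sufficiently large and $s^4\le\frac14\log_2q$, then some choice of parameters makes every test polynomial a nonsquare.
\end{lemma}

\begin{proof}
We first assign to each test polynomial $P$ an irreducible factor $R_P$ of multiplicity one.

In Type I, take $R_P=v'-\mu$. It has degree one in the $w$-variables, with constant coefficients, so it is irreducible. In Type II, take $R_P=P$. Here $v$ and $v'$ are linearly independent, so we may use $v+v'$ and $v-v'$ as coordinates. Then $P$ is linear in $v+v'$, with coprime coefficients $-2\mu$ and $(v-v')^2+\mu^2$. So it is irreducible.

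We claim that if $R_P$ divides a test polynomial $\tilde P$, then $\tilde P/P\in A$. Comparing the $w$-degrees of irreducible factors shows that $P$ and $\tilde P$ have the same type. In Type I, since $\mu\ne0$, we must have $\tilde v'-\tilde\mu=\lambda(v'-\mu)$ for a constant $\lambda$. Then $\tilde v'=\lambda v'$ and $\tilde P=\lambda^2P$. In Type II we have $\tilde P=\lambda P$. Setting all $w$-variables to zero gives $\tilde\mu^2=\lambda\mu^2$, so $\lambda\in A$. This proves the claim.

Keep one test polynomial from each class modulo $A$, and call them $P_1,\dots,P_M$. Then $M\le s^4$, and each has degree at most $4$. By the claim, every nonempty product $P_S=\prod_{\nu\in S}P_\nu$ factors as $RQ$, where $R$ is one of the $R_{P_\nu}$ and $R\nmid Q$.

Choose a $w$-variable $z$ in which $R$ has degree $1$ or $2$ and constant leading coefficient. The resultant of $R$ and $Q\cdot\partial R/\partial z$ with respect to $z$ is a nonzero polynomial of degree at most $16M$. By the Schwartz--Zippel lemma, it vanishes on at most a $16M/q$ fraction of the settings of the other variables. For every other setting, $P_S$ has a simple root in $z$ over $\overline{\F}_q$, and Weil's bound applies. So for uniformly random parameters,
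$$|\mathbb E\,\chi(P_S)|\le\frac{4M}{\sqrt q}+\frac{16M}{q}\le\frac{20M}{\sqrt q},
\qquad\text{and hence}\qquad
\mathbb E\prod_{\nu=1}^M(1-\chi(P_\nu))\ge1-\frac{20M2^M}{\sqrt q}.$$
Choices at which some $P_\nu$ vanishes contribute at most $4M2^M/q$ to the last expectation. Since $2^M\le q^{1/4}$, the other choices contribute a positive amount. One of them therefore has $\chi(P_\nu)=-1$ for all $\nu$.
\end{proof}

Lemmas~\ref{lem:test} and~\ref{lem:weil} complete the proof of Lemma~\ref{lem:fiveB}.

\subsection{Construction for General Stretch}

We use the following result, which belongs to a line of work started in \cite{AKPSS82}.

\begin{theorem}[Delcourt and Postle \cite{DP22}]\label{thm:DP}
For every integer $r\ge3$ and $\beta\in(0,1)$, there is $\alpha>0$ such that the following holds for all large $D$. Let the vertices of an $r$-uniform hypergraph be partitioned into lists of size at least $2D$, with each hyperedge meeting each list at most once. Suppose that
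\begin{itemize}
\item each vertex lies in at most $\alpha D^{r-1}\log D$ hyperedges, and
\item for $2\le j<r$, any $j$ vertices lie together in at most $D^{r-j-\beta}$ hyperedges.
\end{itemize}
Then one can select a vertex from each list so that the selection contains no hyperedge.
\end{theorem}

This is \cite[Theorem 1.16]{DP22} applied to the star forest that joins each list to its members. The conditions there on configurations of size two are vacuous here.

\begin{lemma}\label{lem:general}
Let $k\ge2$, and let $B$ be a graph with $m$ nodes, girth at least $2k$, and maximum degree at most $d$, where $d$ is large. For some integer $s=\Theta(d^{1/2}(\log d)^{-1/(2k)})$, there is a $k$-nested pair with $ms$ nodes and quotient $B$.
\end{lemma}

\begin{proof}
We first show that any $j$ edges of $B$, with $1\le j<2k$, lie on $O(d^{\max\{0,k+1-j\}})$ cycles of length $2k$. For $j=1$ this count appears in \cite{BF24}. On such a cycle the given edges form disjoint paths, separated by gaps of total length $2k-j$. There are $O(1)$ choices for the order and orientation of the paths and the lengths of the gaps. By the girth of $B$, two nodes are joined by at most one path of length $\le k-1$. So a gap of length $h$ can be filled in at most $d^{\max\{0,h-k+1\}}$ ways. These exponents sum to at most $\max\{0,k+1-j\}$, as required.

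The graph $F$ will have node set $V(B)\times[s]$ and clusters $\{x\}\times[s]$. For each edge $xy$ of $B$, form the list of the $s^2$ possible edges between $\{x\}\times[s]$ and $\{y\}\times[s]$. A hyperedge is a set of $2k$ possible edges that forms a cycle lying over a $2k$-cycle of $B$. Any $j<2k$ members of a hyperedge determine the second coordinates of at least $j+1$ of its nodes. So $j$ possible edges lie together in
$$O\left(d^{\max\{0,k+1-j\}}\,s^{2k-j-1}\right)$$
hyperedges.

We apply Theorem~\ref{thm:DP} with $r=2k$, $\beta=1/4$, $D=s^2/2$, and $s=2\lceil Cd^{1/2}(\log d)^{-1/(2k)}\rceil$. For $j=1$, the count is $O(d^ks^{2k-2})=O(C^{-2k}D^{2k-1}\log D)$. This is small enough when the constant $C$ is large. For $2\le j<2k$ we use $d=s^{2+o(1)}$. The count is then at most $s^{4k-2j-1+o(1)}$, which is below $D^{2k-j-1/4}$.

Let $F$ consist of the selected edges, so that its quotient is $B$. A cycle of $F$ projects to a closed trail of $B$ of the same length. If that length is at most $2k$, the trail must be a $2k$-cycle of $B$. The cycle is then a hyperedge, and the selection contains none.
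\end{proof}

\subsection{Proof Wrapup}

Each lower bound now follows from Lemma~\ref{lem:reduce}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The upper bound follows from Theorems~\ref{thm:LS} and~\ref{thm:upper}. For the lower bound, choose a prime $q=\Theta(\sqrt n)$ with $2q^2\le n$, and set $s=\min\{1/(4\eps),\sqrt{q/6}\}\ge1$. Lemma~\ref{lem:two} gives at least $q^3/2$ edges. We may take $m=2\lceil q^2/s\rceil\le4q^2/s$. Hence
$$L_2(n,\eps)\ge qs/16=\Omega(\min\{\eps^{-1}n^{1/2},n^{3/4}\}).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:five}]
Set $s=\lfloor1/(6\eps)\rfloor$, so that $s\ge1$ and $s=\Theta(\eps^{-1})$.

For (a), put $y=(n/(2s^2))^{1/3}$. Since $s\le n^{1/5}/6$, we have $y\ge2s$. Choose a prime $q\in[y/2,y]$. Lemma~\ref{lem:fiveA} gives $L_3(n,\eps)\ge sq/4=\Omega(s^{1/3}n^{1/3})$.

For (b), put $y=(n/(2s))^{1/3}$ and choose a prime $q\equiv3\pmod4$ in $[y/2,y]$. Then $q\ge n^{1/4}$ and $s^4\le6^{-4}\log n\le\frac14\log_2q$. Lemma~\ref{lem:fiveB} gives $L_3(n,\eps)\ge s(q-1)/8=\Omega(s^{2/3}n^{1/3})$.
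\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Take an $m_0$-node graph from $\GC(k-1)$, and put $d=\lceil m_0^{1/(k-1)}\rceil$. By the Moore bound it has $\Theta(m_0d)$ edges. Pass to a bipartite subgraph with at least half the edges; its girth is at least $2k$. Split each node $x$ of degree above $d$ into $\lceil\deg(x)/d\rceil$ nodes of degree at most $d$. This does not decrease the girth. The resulting graph $B$ has $m=\Theta(d^{k-1})$ nodes and $\Omega(md)$ edges.

Apply Lemma~\ref{lem:general}, and let $n=ms=\Theta(d^{k-1/2}(\log d)^{-1/(2k)})$. Then
$$d=\Theta\left(n^{\frac2{2k-1}}(\log n)^{\frac1{k(2k-1)}}\right)\qquad\text{and}\qquad s=o\left(n^{\frac1{2k-1}}\right).$$
So $\eps\le1/(2ks)$ for large $n$, and $L_k(n,\eps)\ge|E(B)|/(2m)=\Omega(d)$.
\end{proof}

\section{Proof of the Upper Bound}

We bound light edges by the Moore bound at girth $>2k$, and heavy edges by the Moore bound at girth $>2k-2$. The second step uses the tree clustering method of Chandra et al.\ \cite{CDNS92}.

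\begin{proof}[Proof of Theorem~\ref{thm:upper}]
The greedy $(2k-1)$-spanner $H$ of the input graph contains a minimum spanning tree $T$ and has weighted girth $>2k$ \cite{ADDJS93,ENS15}. Rescale so that $w(T)=n$, and put $W_0=n^{1/k^2}$.

The unweighted girth of $H$ is at least its weighted girth, so $H$ has $O(n^{1+1/k})$ edges. Those of weight at most $W_0$ thus have total weight $O(n^{1+1/k+1/k^2})$.

Every edge outside $T$ has weight at most $n$, since otherwise its fundamental cycle would violate the weighted girth. Let $\eta=1/(2k)$. For each $W=W_0(1+\eta)^i\le n$ with $i\ge0$, let $E_W$ be the set of edges of $H$ outside $T$ with weight in $(W,(1+\eta)W]$. Cut an Euler tour of $T$, which has length $2n$, into $O(n/W)$ intervals of length at most $\eta W$. Group the nodes by the interval of their first visit. Nodes in one group are within distance $\eta W$ in $T$.

Contract the groups, and suppose that $E_W$ then contains a cycle of length $r\le2k-2$, possibly a loop or a parallel pair. Let $e$ be an edge of this cycle. Its other $r-1$ edges, together with $r$ paths in $T$, form a walk in $H-e$ between the endpoints of $e$. So $e$ lies on a cycle of $H$ of weight at most
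$$r(1+2\eta)W\le(2k-2)(1+1/k)W<2k\cdot w(e).$$
This contradicts the weighted girth of $H$.

The Moore bound now gives $|E_W|=O((n/W)^{1+1/(k-1)})$, and so $w(E_W)=O(n(n/W)^{1/(k-1)})$. These bounds decrease geometrically in $i$. Their sum is
$$O\left(n(n/W_0)^{1/(k-1)}\right)=O\left(n^{1+1/k+1/k^2}\right).$$
Adding the two contributions and $w(T)$, then dividing by $w(T)=n$, proves the theorem.
\end{proof}

\section{Proof of the Weighted Girth Counterexamples}

\begin{proof}[Proof of Theorem~\ref{thm:wgc}]
Let $(F,\cP)$ be $k$-nested, and give the edges of $F$ weight $1$. For each cluster, add a new \emph{hub} node and join it to every member of the cluster by an edge of weight $1/2$. Connect the components with bridges of weight $1$.

Every cycle contains an edge of $F$, so its heaviest edge has weight $1$. As in Lemma~\ref{lem:reduce}, it contains at least $2k$ edges of $F$. If it contains exactly $2k$, then it also passes through a hub, which adds weight $1$. So the weighted girth is at least $2k+1$.

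Attach a unit-weight $(2k+1)$-cycle at one node, which makes the weighted girth exactly $2k+1$. Then pad with pendant edges of total weight at most $1$. For any $n\ge|V(F)|+|\cP|+2k$, this gives an $n$-node graph of lightness at least
$$\frac{|E(F)|}{|V(F)|/2+|\cP|+O(1)}.$$

For weighted girth $3$, let $t=\lfloor\sqrt n\rfloor-1$. Take $F$ to be the complete $t$-partite graph with parts of size $t$, and let its parts be the clusters. This pair is $1$-nested. It has $(1/2-o(1))n^2$ edges, so the lightness is $(1-o(1))n$.

For weighted girth $5$, let $q$ be the largest prime with $2q^2+2\lceil q^{7/4}\rceil+4\le n$. By the prime number theorem, $q=(1-o(1))\sqrt{n/2}$. Lemma~\ref{lem:two} with $s=q^{1/4}$ gives a $2$-nested pair with $2q^2$ nodes, $o(q^2)$ clusters, and $(1-o(1))q^3$ edges. The lightness is $(1-o(1))q=(1/\sqrt2-o(1))\sqrt n$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AKPSS82} M. Ajtai, J. Koml\'os, J. Pintz, J. Spencer, and E. Szemer\'edi. Extremal uncrowded hypergraphs. \emph{J. Combin. Theory Ser. A} 32, 1982.
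\bibitem{ADDJS93} I. Alth\"ofer, G. Das, D. Dobkin, D. Joseph, and J. Soares. On sparse spanners of weighted graphs. \emph{Discrete Comput. Geom.} 9, 1993.
\bibitem{AM22} M. Axenovich and R. Martin. Splits with forbidden subgraphs. \emph{Discrete Math.} 345(2), 2022.
\bibitem{Bodwin25} G. Bodwin. An alternate proof of near-optimal light spanners. \emph{TheoretiCS}, 2025.
\bibitem{BF24} G. Bodwin and J. Flics. A lower bound for light spanners in general graphs. arXiv:2406.04459, 2024.
\bibitem{BTT23} J. Byrne, M. Tait, and C. Timmons. Forbidden subgraphs and complete partitions. arXiv:2308.16728, 2023.
\bibitem{CDNS92} B. Chandra, G. Das, G. Narasimhan, and J. Soares. New sparseness results on graph spanners. \emph{SoCG}, 1992.
\bibitem{CW18} S. Chechik and C. Wulff-Nilsen. Near-optimal light spanners. \emph{ACM Trans. Algorithms} 14(3), 2018.
\bibitem{DP22} M. Delcourt and L. Postle. Finding an almost perfect matching in a hypergraph avoiding forbidden submatchings. arXiv:2204.08981.
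\bibitem{ENS15} M. Elkin, O. Neiman, and S. Solomon. Light spanners. \emph{SIAM J. Discrete Math.} 29(3), 2015.
\bibitem{Erdos} P. Erd\H{o}s. Extremal problems in graph theory. \emph{Proc. Symposium on Theory of Graphs and its Applications}, 1963.
\bibitem{KST54} T. K\H{o}v\'ari, V. T. S\'os, and P. Tur\'an. On a problem of K. Zarankiewicz. \emph{Colloq. Math.} 3, 1954.
\bibitem{LS23} H. Le and S. Solomon. A unified framework for light spanners. \emph{STOC}, 2023.
\bibitem{LN97} R. Lidl and H. Niederreiter. \emph{Finite Fields}, 2nd ed. Cambridge University Press, 1997.
\bibitem{Wenger91} R. Wenger. Extremal graphs with no $C^4$'s, $C^6$'s, or $C^{10}$'s. \emph{J. Combin. Theory Ser. B} 52, 1991.
\end{thebibliography}
\end{document}
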